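\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{{\bf P}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A sharp Castelnuovo lemma in every degree above two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Eisenbud--Harris conjecture predicts that points in symmetric position which impose few conditions on quadrics lie on a curve of small degree. We prove the corresponding statement for forms of every degree $t\geq 3$, with optimal numerical hypotheses. More generally, we prove an inverse theorem for Castelnuovo's subadditivity inequality, which detects curves of arbitrarily large degree. The curve is produced by a determinantal identity and by differentiating relations among generic forms.
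\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\PP^n$ be a set of $d$ points in symmetric position (Definition \ref{def_sym}), for instance a generic hyperplane section of an integral nondegenerate curve. Let $h$ be its Hilbert function, and put $h_t=h(t)-h(t-1)$. Castelnuovo's bound on the genus rests on the inequality $h_t\geq n$, which holds as long as $h(t)<d$. To refine the bound, one needs to know what it means for $h_t$ to be close to $n$. The expected answer is that $\Gamma$ lies on a curve of degree at most $h_t$.

For $t=2$ this is a conjecture of Eisenbud--Harris (\cite{EH}, see also \cite{EGH}). It is known for $h_2\leq n+1$ by work of Castelnuovo, Fano and Eisenbud--Harris. Petrakiev (\cite{P}) proved it for $h_2=n+2$ ($n\geq5$) and $h_2=n+3$ ($n\geq 7$), and Rathmann (\cite{R}) proved an infinitesimal version. For arbitrary $t$, the minimal value $h_t=n$ was treated by Yanagawa (\cite{Y}). The results of Bigatti--Geramita--Migliore (\cite{BGM}) and Ahn--Migliore (\cite{AM}) allow larger values. They need an equality $h_t=h_{t+1}$, and they need $t$ to be at least $h_t$, respectively larger than a reduction number of $\Gamma$.
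\bigskip

We settle the question for every $t\geq 3$:

\smallskip
\noindent{\it If $h_t=n+g$ with $g\leq n-2$, and $d\geq h(t)+g+2$, then $\Gamma$ lies on an irreducible curve of degree at most $n+g$.}
\smallskip

\noindent Neither inequality can be weakened (Remark \ref{rmk_sharp}). This is the case $j=1$ of Theorem \ref{thm_main}, which describes when $h(l+j)$ is close to its lower bound $h(l)+h(j)-1$, for all $l\geq 2j$. As an application, a Cohen--Macaulay domain with a small entry in the interior of its $h$-vector defines a divisor on a variety of small degree (Corollary \ref{cor_cm}).

We do not prove the original conjecture, $t=2$, in full. We obtain its conclusion for all $h_2\leq 2n-2$ when $\Gamma$ imposes dependent conditions on quartics, and in particular when $d\geq 81(n+1)$ (Corollary \ref{cor_quad}). As in \cite{P}, the proofs use symmetric position, and not only uniform position.
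\bigskip

All of this follows from a theorem on two subspaces $V,W$ of a field extension whose product $VW$ is small (Theorem \ref{thm_pair}). It is an analogue of Freiman's $3k-4$ theorem. For function fields, such an analogue is due to Couvreur--Z\'emor (\cite{CZ}). For finite sets, where the curve has to be constructed, the recent paper \cite{CTZ} treats the case $\dim V^2=2\dim V$.

The proof has two ingredients. The first is a determinant of three relations (Section \ref{sec_det}), a relative of the $2\times2$ minors in the scroll construction of Fano and Eisenbud--Harris. It yields either a curve through $\Gamma$, or a bilinear form that annihilates four generic vectors. In the second case we differentiate with respect to these vectors, a device familiar from the lifting theorems of Laudal and Strano (see \cite{G}). The kernels of the form then give a pair with a much smaller product, to which induction applies. Differentiating once more, we show that the resulting curve does not depend on the four vectors (Section \ref{sec_main}).

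\subsubsection*{Notation and conventions}
All fields have characteristic $0$. For subspaces $V,W$ of a commutative algebra, $VW$ is the span of the products $xu$ with $x\in V$ and $u\in W$. Dimensions are denoted by the matching small letters: $v=\dim V$, $w'=\dim W'$, and so on. We write $\PP V^*$ for the space of lines in $V^*$. Geometric statements refer to an algebraically closed extension $\Omega$ of the ground field, and we often omit extension of scalars from the notation.

We use freely the following facts about an integral nondegenerate curve $X\subset\PP^r$ (\cite{ACGH}, Ch.~III). The monodromy group of a general hyperplane section is the full symmetric group. Any $r$ points of such a section are independent, and are general points of $X$. The span of at most $r-1$ general points of $X$ contains no other point of $X$. Finally, if $\deg X\leq 2r-1$, then $p_a(X)\leq\deg X-r$.

\section{Hilbert functions with slow growth}

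\subsection{The classical inequality and the conjecture}

\begin{definition}[cf.~\cite{P}]\label{def_sym}
A field extension $F/K$ of degree $d$ is {\it symmetric} if its normal closure has Galois group $S_d$. A nondegenerate set $\Gamma\subset\PP^n$ is in {\it symmetric position} if it is the set of geometric points of a subscheme $\operatorname{Spec}F\subset\PP^n_K$ with $F/K$ symmetric.
\end{definition}

Such a set satisfies Castelnuovo's inequality
\begin{equation}\label{eq_sub}
h(l+j)\geq\min\{d,\ h(l)+h(j)-1\}.
\end{equation}
The following conjecture concerns near equality for $l=j=1$.

\begin{conjecture}[Eisenbud--Harris, in the form given in \cite{P}]\label{conj}
Let $\Gamma\subset\PP^n$ be in symmetric position. If $h(2)=2n+m$ with $m\leq n-2$, and $d\geq 2n+2m+1$, then $\Gamma$ lies on a curve of degree at most $n+m-1$.
\end{conjecture}

With $g=m-1$ we have $h_2=n+g$, and the condition on $d$ reads $d\geq h(2)+g+2$.

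\subsection{New results}

\begin{theorem}\label{thm_main}
Let $\Gamma\subset\PP^n$ be a set of $d$ points in symmetric position. Let $j\geq1$ and $l\geq 2j$, and write $h(l+j)=h(l)+h(j)-1+g$. Suppose that
\[
g\leq h(j)-3\qquad\text{and}\qquad d\geq h(l+j)+g+2 .
\]
Then $\Gamma$ lies on an irreducible curve of degree at most $(h(l+j)-h(l))/j$.
\end{theorem}

In particular, if $\Gamma$ lies on no irreducible curve of degree less than $s$, then for $l\geq 2j$ inequality (\ref{eq_sub}) is supplemented by
\[
h(l+j)\geq\min\{\,h(l)+js,\ \ h(l)+2h(j)-3,\ \ d-h(j)+2\,\}.
\]
There is no restriction on $s$ here.

\begin{remark}\label{rmk_sharp}
Let $j=1$, $t=l+1\geq3$ and $n\geq 3$. Then both hypotheses are sharp.

For $0\leq g\leq n-2$, let $Y\subset\PP^n$ be a smooth linearly normal curve of genus $g+1$ and degree $n+g+1$. It is projectively normal with $h$-vector $(1,n-1,g+1)$, and is cut out by cubics. Its section $\Gamma$ by a generic hypersurface of degree $t$ has $h_t=n+g$ and $d=h(t)+g+1$. If instead $Y$ is a canonical curve, with $h$-vector $(1,n-1,n-1,1)$, we get $g=n-1$ and $d=h(t)+g+2$.

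In both cases $d=t(n+g+1)$, and $\Gamma$ is cut out by forms of degree $t$. By B\'ezout's theorem, $\Gamma$ lies on no curve of degree $\leq n+g$.
\end{remark}

\begin{cor}\label{cor_cm}
Let $X$ be an integral, arithmetically Cohen--Macaulay variety of positive dimension over an algebraically closed field, with $h$-vector $(1,n,h_2,\dots,h_s)$, $h_s\neq0$. If $h_t\leq 2n-2$ for some $t$ with $3\leq t\leq s-2$, then $X$ is a divisor on a variety of degree at most $h_t$. If $X$ is arithmetically Gorenstein and $s\geq5$, the same holds for $t=2$.
\end{cor}

\begin{cor}\label{cor_quad}
Let $\Gamma\subset\PP^n$ be in symmetric position, with $h(2)=2n+m$ and $m\leq n-1$. If $h(4)<d$, and in particular if $d\geq81(n+1)$, then $\Gamma$ lies on an irreducible curve of degree at most $n+m-1$.
\end{cor}

\subsection{Reduction to a statement on products}

Let $F/K$ be symmetric of degree $d$, and let $\Gamma=\operatorname{Hom}_K(F,\Omega)$. We view elements of $F\otimes\Omega$ as functions on $\Gamma$. A nonzero element of $F$ vanishes nowhere. For nonzero $K$-subspaces $V,W\subset F$, put
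\[
g(V,W)=\dim VW-v-w+1 .
\]
A {\it relation} of $(V,W)$ is an element of the kernel of $V\otimes W\to VW$. The relations cut out a subscheme
\[
B(V,W)\subset\PP V^*\times\PP W^* ,
\]
and evaluation at $q\in\Gamma$ gives a point of $B(V,W)$, again denoted by $q$.

\begin{definition}
The pair $(V,W)$ is {\it admissible} if $V^3W\neq F$ and, with $g=g(V,W)$, we have $v\geq g+3$ and $w\geq g+2$.
\end{definition}

\begin{theorem}\label{thm_pair}
If $(V,W)$ is admissible, then $B(V,W)$ contains an irreducible curve passing through all points of $\Gamma$. Its image in $\PP V^*$ has degree $e\leq \dim VW-w$, and $3e<d$.
\end{theorem}

This is proved in Sections \ref{sec_pairs} and \ref{sec_main}. We first derive the other statements from it. For $\Gamma\subset\PP^n$ in symmetric position, let $V_1\subset F$ be the space of linear forms, divided by one of them. Then $1\in V_1$ and $h(i)=\dim V_1^i$.

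\begin{proof}[Proof of Theorem \ref{thm_main}]
Put $V=V_1^j$ and $W=(V_1^{l+j})^\perp$, where $\perp$ refers to the trace form. Then $w=d-h(l+j)\geq g+2$. Since $VW\subset(V_1^l)^\perp$, we have $\dim VW-w\leq h(l+j)-h(l)$, that is, $g(V,W)\leq g$. Since $3j\leq l+j$, the trace vanishes on $V^3W$. So the pair is admissible.

Hence the $j$-th Veronese image of $\Gamma$ lies on an irreducible curve of degree $e\leq h(l+j)-h(l)$, with $2e<d$. The Veronese variety is cut out by quadrics, so it contains this curve. The corresponding curve in $\PP^n$ has degree $e/j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cm}]
Let $\Gamma\subset\PP^n$ be a generic zero-dimensional linear section of $X$. It has the same $h$-vector. By (\ref{eq_sub}) we have $h_{t+1}\geq n$, so $d-h(t)\geq n+1$. The previous proof gives an irreducible curve $D\supset\Gamma$ of degree $e\leq h_t$, with $3e<d$.

By Lemma \ref{lemma_cubic} below, $D$ is a component of the intersection of the cubics containing $\Gamma$. These cubics are the restrictions of the cubics containing $X$. By Bertini's theorem, $D$ is the generic linear section of a component $Y$ of the intersection of the latter. Then $Y\supset X$, $\dim Y=\dim X+1$ and $\deg Y=e$. In the Gorenstein case, $h_2=h_{s-2}$.
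\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_quad}]
If $h(4)<d$, the pair $(V_1,V_1)$ is admissible, with $g=m-1$. It remains to show that $h(4)<81(n+1)$. This is the linear Pl\"unnecke inequality (\cite{Le}), and we recall the argument of Petridis (\cite{Pe}).

Choose $0\neq U\subset V_1$ minimizing $\kappa=\dim UV_1/\dim U$, so that $\kappa<3$. Let $Y_i=\langle y_1,\dots,y_i\rangle$ be a flag in a subspace $Y\subset F$, and put $U_i=\{x\in U: xy_i\in UY_{i-1}\}$. Then
\begin{align*}
\dim (UV_1Y_i/UV_1Y_{i-1})&\leq\dim UV_1-\dim U_iV_1\\
&\leq\kappa\dim(U/U_i)=\kappa\dim(UY_i/UY_{i-1}).
\end{align*}
So $\dim UV_1Y\leq\kappa\dim UY$ for every $Y$, and $h(4)\leq\dim UV_1^4\leq\kappa^4(n+1)$.
\end{proof}

\section{Pairs of subspaces with small product}\label{sec_pairs}

\subsection{Basic setup}

For $J\subset\Gamma$, let $K(J)$ be the field generated by the images of the embeddings in $J$. Let $V(-J)$ be the space of elements of $V\otimes K(J)$ that vanish on $J$. Over $K(J)$, the set $\Gamma\setminus J$ again comes from a symmetric extension. A purely transcendental extension of the ground field also preserves symmetry.

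A subspace of $V^*$ that is defined over $K(J)$ and contains one point of $\Gamma\setminus J$ contains all of them. It follows that any $v$ points of $\Gamma$ are independent in $V^*$. Separating points by products $xu$, we get
\begin{equation}\label{eq_cd}
\dim VW\geq\min\{d,\ v+w-1\}.
\end{equation}

For the rest of this section $(V,W)$ is admissible, $g=g(V,W)$ and $B=B(V,W)$. By (\ref{eq_cd}), $g\geq0$. Fix $0\neq\omega\in F$ with $\Tr(\omega V^3W)=0$. Since $\omega V^2$ is orthogonal to $VW$,
\begin{equation}\label{eq_d}
d\geq\dim V^2+\dim VW\geq 3v+w+g-2 .
\end{equation}
In particular, even over $\Omega$, the product of nonzero elements of $V$ and $W$ is nonzero.

We identify $(VW)^*$ with the space of bilinear forms on $V\times W$ that vanish on the relations. Thus $B$ parametrizes its elements of rank one. We record two dimension counts.

\begin{lemma}\label{lemma_count}
Put $\mu=\min\{w,v-1\}\geq g+2$.

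(a) There are no independent $\ell_1,\dots,\ell_{v-1}\in V^*$ and two-dimensional subspaces $M_i\subset W^*$ with $\ell_i\otimes M_i\subset(VW)^*$ for all $i$.

(b) Suppose that $0\neq a\in V$ vanishes at $N$ points of $B$, of which any $v-1$ are independent in $V^*$ and any $\mu$ are independent in $W^*$. Then $N\leq v-1+g$.

Both statements remain true, with the same $\mu$, if $V$ and $W$ are interchanged.
\end{lemma}

\begin{proof}
(a) Otherwise we have $2(v-1)$ independent forms vanishing on $xW$, where $x\neq0$ is killed by all the $\ell_i$. This gives $g\geq v-1$. After the interchange it gives $g\geq w-1$. Both are false.

(b) Otherwise take $v+g$ of the points. Any one of them is separated from the rest by a product $xu$, where $x\in V$ vanishes at $v-2$ points and $u\in W$ at the remaining $g+1\leq\mu-1$. So we have $v+g$ independent forms vanishing on $aW$. But $aW$ has codimension $v-1+g$ in $VW$. The interchanged case is identical.
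\end{proof}

\subsection{The base locus of the relations}

For $q\in\Gamma$, the annihilator of $V(-q)W(-q)$ in $(VW)^*$ consists of the forms $\ell\otimes q+q\otimes m$ that vanish on the relations. Modulo $q\otimes q$, this is the Zariski tangent space $T_qB$. Hence
\begin{equation}\label{eq_tan}
\dim V(-q)W(-q)=\dim VW-1-\dim T_qB .
\end{equation}

\begin{lemma}\label{lemma_tan}
For $q\in\Gamma$, the map $T_qB\to T_q\PP V^*$ is injective, and $\dim T_qB\leq1$.
\end{lemma}

\begin{proof}
If injectivity fails at one point of $\Gamma$, it fails at all of them, contrary to Lemma \ref{lemma_count}(a).

Suppose that $\dim T_qB\geq2$. For each $q$, the form $q\otimes q$ and two tangent vectors defined over $K(q)$ give a three-dimensional subspace $\Lambda_q\subset V^*$ containing $q$. Let $k=\min\{v-2,w-1\}$ and choose distinct $q_1,\dots,q_k\in\Gamma$. Let $V_{(i)}\subset V$ and $W_{(i)}\subset W$ be the subspaces vanishing at $q_1,\dots,q_i$.

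For $j<i$, the subspace $\Lambda_{q_i}+\langle q_1,\dots,q_{j-1}\rangle$ is proper and is defined over $K(q_i,q_1,\dots,q_{j-1})$, so it does not contain $q_j$. Therefore $\Lambda_{q_i}$ injects into $V_{(i-1)}^*$. The three forms at $q_i$ are thus independent on $V_{(i-1)}u$, for any $u\in W_{(i-1)}$ with $u(q_i)\neq0$. They vanish on $V_{(i)}W_{(i)}$. Using (\ref{eq_cd}), we get
\[
\dim VW\geq 3k+(v-k)+(w-k)-1 .
\]
So $g\geq k$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma_all}
If $B$ contains a curve through one point of $\Gamma$, then it contains an irreducible curve through all of $\Gamma$. This curve is unique, and is smooth along $\Gamma$.
\end{lemma}

\begin{proof}
By symmetry and Lemma \ref{lemma_tan}, $B$ is smooth of dimension one at each $q\in\Gamma$. Let $Y_q$ be the component through $q$. Its image $X_q\subset\PP V^*$ is a curve. By symmetry, the $Y_q$ are all equal or all distinct, and so are the $X_q$. Suppose that the $Y_q$ are distinct. Then the $X_q$ are distinct too, by Lemma \ref{lemma_count}(a) applied to general points of a common image.

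By biduality, if $X_q$ is not a line, a general hyperplane tangent to $X_q$ is transverse to the other curves. So the monodromy group of a general hyperplane section of $\bigcup X_q$ contains a transposition supported on $X_q$. It is therefore the product of the symmetric groups of the individual curves. Consequently, for $J\subset\Gamma$ of size $v-1$, only one component of
\[
I_J=\{(a,(\ell_q)_{q\in J})\in\PP V\times\textstyle\prod_{q\in J}X_q:\ \ell_q(a)=0\}
\]
dominates $\PP V$.

The locus in $I_J$ where the $\ell_q$ are independent is irreducible of dimension $v-1$. It contains the point $(a_J,J)$, where $a_J$ spans $V(-J)$. The hyperplane $a_J=0$ contains no $X_q$ with $q\in J$. Otherwise, by symmetry, $X_q$ would lie in all such hyperplanes through $q$, and these meet only in $q$. So this locus has a finite nonempty fibre over $\PP V$, and its closure is the dominant component.

Now let $a\in V$ be general, and choose a zero of $a$ on each $Y_q$. By the above, the zeros indexed by any $J$ form a general point of $\prod_{q\in J}Y_q$. The independence conditions of Lemma \ref{lemma_count}(b) hold for $\Gamma$, hence for these $d$ zeros. So $d\leq v-1+g$, contrary to (\ref{eq_d}).
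\end{proof}

\begin{lemma}\label{lemma_deg}
Let $C\subset B$ be an irreducible curve containing $\Gamma$. Then $C$ maps birationally to its images in $\PP V^*$ and $\PP W^*$. Their degrees $e$ and $e'$ satisfy
\[
e\leq v-1+g,\qquad e'\leq w-1+g,\qquad\dim V^2\geq v+e,\qquad 3e<d .
\]
\end{lemma}

\begin{proof}
Both images are nondegenerate, so birationality follows from Lemma \ref{lemma_count}(a).

Any $v-1$ zeros on $C$ of a general $a\in V$ are general points of $C$. So Lemma \ref{lemma_count}(b) bounds $e$. Any $w-1$ zeros of a general $u\in W$ are also general points of $C$. Since $\mu-1\leq\min\{w-1,v-2\}$, the span in $\PP V^*$ of $\mu-1$ of these zeros contains the image of no other point of $C$. So any $\mu$ of them are independent in $V^*$, and Lemma \ref{lemma_count}(b) bounds $e'$.

By (\ref{eq_d}) we have $2e<d$, so the quadrics of $\PP V^*$ that contain $\Gamma$ contain the image of $C$. As $e\leq2v-4$, a general hyperplane section of this image imposes $e$ conditions on quadrics. Hence $\dim V^2\geq v+e$. Now (\ref{eq_d}) gives $d\geq(v+e)+(v+2g+1)>3e$.
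\end{proof}

\subsection{A determinantal construction}\label{sec_det}

Fix $q\in\Gamma$, and put
\[
K_0=K(q),\qquad \Gamma'=\Gamma\setminus\{q\},\qquad S=V(-q),\qquad T=W(-q).
\]
Choose $x_0\in V$ and $u_0\in W$, defined over $K_0$, with $x_0(q)=u_0(q)=1$. Let $a\in S$ and $c_1,c_2,c_3\in T$ be generic, which means that their coordinates are independent variables over $K_0$. Write $c=(c_1,c_2,c_3)$.

\begin{prop}\label{prop_det}
Suppose that $B$ contains no curve through $q$. Then there is a space $\mc M$ of bilinear forms on $S\times T$, defined over $K_0$, such that:
\begin{enumerate}
\item $\mc M\supset(ST)^*$ and $\dim\mc M\leq\dim VW-1$;
\item some nonzero $\varphi\in\mc M\otimes K_0(a,c)$ satisfies $\varphi(a,\cdot)=0$ and $\varphi(\cdot,c_i)=0$ for $i=1,2,3$.
\end{enumerate}
\end{prop}

\begin{proof}
If $aT+\sum c_iS\neq ST$, take $\mc M=(ST)^*$. So assume that
\begin{equation}\label{eq_max}
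aT+\textstyle\sum c_iS=ST .
\end{equation}
By (\ref{eq_tan}) and Lemma \ref{lemma_tan}, the space $(VW)(-q)/ST$ has dimension at most one and is spanned by $au_0$. Hence $aW+\sum c_iS=(VW)(-q)$. Expressing $c_jx_0$ in this way, we get three relations
\[
a\psi_j+\sum_{i=1}^3c_ih_{ij}=0,\qquad \psi_j\in W,\quad h_{ij}\in V,\quad j=1,2,3,
\]
in which $(h_{ij}(q))$ is the identity matrix.
\medskip

{\it Step 1. We deform the relations.} Put $\tilde a=a+\varepsilon x_0$ and $\tilde c_i=c_i+\lambda_iu_0$. Over the ring of power series in $\varepsilon,\lambda_1,\lambda_2,\lambda_3$, consider the linear map
\[
(\psi,h_1,h_2,h_3,f)\longmapsto\tilde a\psi+\textstyle\sum\tilde c_ih_i-fx_0u_0\in VW ,
\]
where $\psi\in W$, $h_i\in V$ and $f$ is a scalar. It is surjective at the origin. So the three relations lift to elements $(\tilde\psi_j,\tilde h_{ij},f_j)$ of its kernel. Evaluation at $q$ gives
\[
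f_j=\varepsilon\tilde\psi_j(q)+\textstyle\sum_i\lambda_i\tilde h_{ij}(q).
\]
By the implicit function theorem, we can solve $f_1=f_2=f_3=0$ for the $\lambda_i$ as power series in $\varepsilon$ without constant term. We obtain three relations $\tilde a\tilde\psi_j+\sum\tilde c_i\tilde h_{ij}=0$ over $K_0(a,c)[[\varepsilon]]$.

Let $\Delta=\det(\tilde h_{ij})\in V^3$. By Cramer's rule, $\tilde c_i\Delta\in\tilde aV^2W$. Define
\[
\theta(x,u)=\varepsilon\,\Tr\big(\omega xu\Delta/\tilde a\big),\qquad x\in V,\ u\in W .
\]
We have $\tilde a(q)=\varepsilon$, and $\tilde a$ is a unit at the other points of $\Gamma$. So $\theta$ takes values in power series, and reduces modulo $\varepsilon$ to a nonzero multiple of $q\otimes q$. It vanishes on the relations of $(V,W)$. Since $\Tr(\omega V^3W)=0$, we also have
\[
\theta(\tilde a,\cdot)=0,\qquad\theta(\cdot,\tilde c_i)=0 .
\]

{\it Step 2. We compare $\theta$ with a form of rank one.} Rescale $\theta$ so that $\theta(x_0,u_0)=1$. Put
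\[
\ell=\theta(\cdot,u_0),\qquad m=\theta(x_0,\cdot),\qquad \Sigma=\theta-\ell\otimes m .
\]
Then $\Sigma$ annihilates $x_0$, $u_0$, $\tilde a$ and the $\tilde c_i$, hence also $a$ and the $c_i$. As $\ell(a)=-\varepsilon$, the pair $(\ell,m)$ is a smooth formal arc centred at $q$. It does not lie in $B$, by hypothesis, so $\Sigma\neq0$.

Write $\Sigma=\varepsilon^k\varphi+\cdots$ with $k\geq1$, and view $\varphi$ as a nonzero form on $S\times T$. It annihilates $a$ and the $c_i$. The arc lies in $B$ modulo $\varepsilon^k$, and every relation $R$ of $(S,T)$ satisfies
\begin{equation}\label{eq_obs}
(\ell\otimes m)(R)\equiv-\varepsilon^k\varphi(R)\pmod{\varepsilon^{k+1}} .
\end{equation}

Both $\ell|_S$ and $m|_T$ are divisible by $\varepsilon$. If $k=1$, then (\ref{eq_obs}) gives $\varphi\in(ST)^*$, contrary to (\ref{eq_max}). So $k\geq2$. Hence $\dim T_qB=1$ and $\dim ST=\dim VW-2$.

Thus $B$ is curvilinear at $q$. Modulo $\varepsilon^k$, the arc parametrizes the unique subscheme of $B$ of length $k$ supported at $q$, and this subscheme is defined over $K_0$. The left side of (\ref{eq_obs}), taken modulo $\varepsilon^{k+1}$, depends only on the arc modulo $\varepsilon^k$. A change of parameter multiplies it by a scalar. So the functional $R\mapsto\varphi(R)$ is a multiple of a functional $\kappa$ defined over $K_0$.

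Let $\mc M$ be the space of forms on $S\times T$ whose restriction to the relations is a multiple of $\kappa$. Then $\dim\mc M\leq\dim ST+1$, and $\mc M$ has the required properties.
\end{proof}

\section{Main results}\label{sec_main}

\subsection{The strategy}

We prove Theorem \ref{thm_pair} by induction on $v+w$, for all symmetric extensions at once. By Lemmas \ref{lemma_all} and \ref{lemma_deg}, it is enough to find a curve in $B$ through one point of $\Gamma$. We keep the notation of Section \ref{sec_det}, and use two auxiliary results from Section \ref{sec_aux}.

Induction will be applied to an admissible pair on $\Gamma'$. Let $C$ be the normalization of the resulting curve, so that $\Gamma'\subset C$. The two members of the pair become base point free spaces of sections of line bundles $L$ and $L'$, of degrees $e$ and $e'$. We trivialize $L$ and $L'$ on a neighbourhood of $\Gamma'$, in such a way that each of these sections restricts to the given function on $\Gamma'$. Rational sections thereby become elements of $\Omega(C)$.

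A {\it lift} of a function $x$ on $\Gamma'$ is a rational section $\hat x$ that is regular along $\Gamma'$ and restricts to $x$. Suppose that $V$ and $W$ lift linearly to sections of $L(Z)$ and $L'(Z')$, where $Z,Z'$ are effective divisors disjoint from $\Gamma'$, and that
\begin{equation}\label{eq_goal}
e+e'+\deg Z+\deg Z'<d-1 .
\end{equation}
Then every relation of $(V,W)$ holds on $C$, since it holds on $\Gamma'$. So $C$ maps to a curve in $B$ through $\Gamma'$. Our task is to construct such lifts.

\subsection{The case $w\geq v$}

The pair $(V,T)$ on $\Gamma'$ has $g(V,T)\leq g$, and $\dim T\geq v-1\geq g+2$. So it is admissible, and induction gives a curve $C$. By (\ref{eq_d}) and Lemma \ref{lemma_deg}, applied to this pair,
\[
d-1\geq(v+e)+(v+e')>2e+e' .
\]
The subspace $\{x\in V: xu_0\in VT\}$ has codimension at most $\dim VW-\dim VT\leq g+1$, so it is nonzero. By Lemma \ref{lemma_lift}, $u_0$ lifts to $L'(Z')$ with $\deg Z'\leq e$. Hence (\ref{eq_goal}) holds with $Z=0$.

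\subsection{The case $w<v$}

Suppose that $B$ contains no curve through $q$, and let $\mc M$ be as in Proposition \ref{prop_det}. Let $\varphi$ be a generic element of the vector space of those forms in $\mc M\otimes K_0(a,c)$ that annihilate $a$ and the $c_i$. The field $K_1=K_0(a,c,\varphi)$ is purely transcendental over $K_0(a,c)$. We work over $K_1$, and take for $\Omega$ its algebraic closure.

Let $s\geq1$ be the rank of $\varphi$, and let $V'\subset S$ and $W'\subset T$ be its two kernels. Then
\[
v'=v-1-s,\qquad w'=w-1-s,\qquad a\in V',\qquad c_i\in W' .
\]
The $c_i$ are generic in $T$ and do not span it, so they are independent.

Moreover, $(a,c)$ is a generic point of $V'\times W'\times W'\times W'$ over $K_0(\varphi)$. Indeed, consider the variety of all $(a^*,c^*,\varphi^*)$ such that $\varphi^*\in\mc M$ annihilates $a^*$ and the $c_i^*$. The closure $I$ of $(a,c,\varphi)$ is one of its components. The triples whose last entry lies in a small dense open subset of the image of $I$ form a vector bundle over that subset. This bundle is irreducible and contains a dense subset of $I$, so its closure is $I$.
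\medskip

{\it Step 1. The pair $(V',W')$ on $\Gamma'$ is admissible.} A derivation $\delta$ of $K_1/K_0$ acts on $S$, $T$ and $\mc M$ through the coefficients, and $\delta a$, $\delta c_i$ may be prescribed freely. For $y\in V'$ and $u\in W'$, differentiating $\varphi(y,\cdot)=0$ and $\varphi(\cdot,u)=0$ gives
\begin{equation}\label{eq_first}
(\delta\varphi)(y,\cdot)=-\varphi(\delta y,\cdot),\qquad(\delta\varphi)(\cdot,u)=-\varphi(\cdot,\delta u).
\end{equation}
So $\delta\varphi$ vanishes on $V'\times W'$. Taking $y=a$ and $u=c_i$, we see that $\varphi$ and the forms $\delta\varphi$ span a subspace of $\mc M$ of dimension at least $4s+1$. Since $(ST)^*\subset\mc M$,
\[
\dim V'W'\leq\dim\mc M-4s-1\leq\dim VW-4s-2 .
\]
Hence $g'=g(V',W')\leq g-2s$, so $v'\geq g'+s+2$ and $w'\geq g'+s+1$. The trace over $\Gamma'$ vanishes on $\omega S^3T$. So the pair is admissible.

Let $C$ be the curve given by induction. By Lemma \ref{lemma_deg},
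\begin{equation}\label{eq_e}
e\leq v'-1+g'\leq v+g-3s-2,\qquad e'\leq w+g-3s-2 ,
\end{equation}
and $\dim V^2>\dim V'^2\geq v'+e$. So (\ref{eq_d}) gives $d-1\geq e+2v+2g-s$. Since $w<v$ and $g<v$, it follows that
\begin{equation}\label{eq_room}
\max\{3e,\ \ 2e+e',\ \ e+2e',\ \ e+3g,\ \ 2e+2g,\ \ e+e'+2g\}<d-1 .
\end{equation}

The curve $C$ is defined over the algebraic closure of $K_0(\varphi)$, and $W'$ maps it birationally. As the $c_i$ are generic in $W'$, the functions
\[
f_2=\hat c_2/\hat c_1,\qquad f_3=\hat c_3/\hat c_1
\]
have degree $e'$ and generate $\Omega(C)$.
\medskip

{\it Step 2. Varying $a$ with $c$ fixed.} Let $\delta$ be a derivation of $K_1/K_0(c)$ with $\delta a\notin V'$. The maps $V'\to S/V'$ and $W'\to T/W'$ induced by $\delta$ are $K_1$-linear. Let $V''$ and $W''$ be their kernels, of codimensions $\sigma$ and $\tau$. Then $1\leq\sigma\leq s$, $\tau\leq s$, $v''\geq2$ and $c_i\in W''$.

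\smallskip
{\bf Claim.} {\it There are an extension $\delta_1$ of $\delta$ to $\Omega(C)$ and an element $\rho\in\Omega(C)$ such that $\delta_1f_2=\delta_1f_3=0$ and}
\begin{equation}\label{eq_conn}
\delta_1\hat y=\widehat{\delta y}+\rho\hat y\qquad\text{for all } y\in V'' .
\end{equation}

Choose a function $z$ that is a local parameter at every point of $\Gamma'$, and let $\delta_0$ be the extension of $\delta$ with $\delta_0z=0$. For $y$ in $V''$ or in $W''$, put $\nu(y)=\delta_0\hat y-\widehat{\delta y}$. This is linear in $y$. We view $\nu$ as a vector field along the generic point of $C$, and show that it is tangent to the curve.
\smallskip

{\it Case I: $2\sigma\geq s$.} Let $\delta'$ be any derivation of $K_1/K_0$. Differentiating $(\delta'\varphi)(y,u)=0$ and using (\ref{eq_first}), we find
\[
(\delta\delta'\varphi)(y,u)=\varphi(\delta y,\delta'u)+\varphi(\delta'y,\delta u),\qquad y\in V',\ u\in W' .
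\]
So $\delta\delta'\varphi\in\mc M$ vanishes on $V''\times W''$, and $(\delta\delta'\varphi)(y,c_i)=\varphi(\delta y,\delta'c_i)$. As $\delta'$ varies, we get $3\sigma$ forms that are independent on $V'\times\langle c_1,c_2,c_3\rangle$.

If $\tau=s$, there is one more. The form $\delta\delta\varphi$ vanishes on $V'\times\langle c_1,c_2,c_3\rangle$, while $(\delta\delta\varphi)(a,u)=2\varphi(\delta a,\delta u)$ is nonzero for some $u\in W'$. Put $\iota=1$ if $\tau=s$, and $\iota=0$ otherwise. Together with Step 1, this gives
\[
g''=g(V'',W'')\leq g-2s-2\sigma+\tau-\iota .
\]
Therefore
\begin{align*}
v''-g''&\geq2+s+\sigma-\tau\geq3,\\
w''-g''&\geq1+s+2\sigma-2\tau+\iota\geq1+2(s-\tau)+\iota\geq2 .
\end{align*}
So $(V'',W'')$ is admissible. By Lemma \ref{lemma_tan} and semicontinuity, the tangent space of $B(V'',W'')$ at the generic point of the image of $C$ has dimension one.

If $\sum y_iu_i=0$ is a relation of $(V'',W'')$, then $\sum(\delta y_i\,u_i+y_i\,\delta u_i)=0$ is a relation of $(V',W')$. Both hold on $C$. Applying $\delta_0$ to the first and subtracting the second, we get
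\[
\textstyle\sum\big(\nu(y_i)\hat u_i+\hat y_i\nu(u_i)\big)=0 .
\]
So $\nu$ is tangent to $B(V'',W'')$, and hence to the curve. That is, there are an $\Omega$-derivation $D$ of $\Omega(C)$ and $\rho,\rho'\in\Omega(C)$ with
\[
\nu(y)=D\hat y+\rho\hat y\quad(y\in V''),\qquad \nu(u)=D\hat u+\rho'\hat u\quad(u\in W'').
\]
Put $\delta_1=\delta_0-D$. Then (\ref{eq_conn}) holds, and $\delta_1\hat c_i=\rho'\hat c_i$. The Claim follows.
\smallskip

{\it Case II: $2\sigma<s$.} Put $r=v''-1$. By (\ref{eq_e}),
\[
e\leq2v-3s-5\leq2r-2 .
\]
So $V''$ maps $C$ birationally onto a curve $X''\subset\PP^r$. Since $3e<d-1$, every cubic equation among elements of $V'$ holds on $C$. Differentiating the cubic equations among elements of $V''$, as in Case I, we see that $\nu$ is tangent to every cubic containing $X''$. By Lemma \ref{lemma_cubic}, $\nu(y)=D\hat y+\rho\hat y$ on $V''$ for some $D$ and $\rho$. So $\delta_1=\delta_0-D$ satisfies (\ref{eq_conn}).

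It remains to show that $\delta_1f_i=0$. We do so by counting zeros and poles. For $p\in C$, let $\alpha_0<\alpha_1$ be the two smallest orders of vanishing at $p$ of $V''\subset H^0(L)$, attained by $y_0$ and $y_1$. Then $\sum_p\alpha_0=e-\deg X''$. The branch of $X''$ at $p$ has multiplicity $\alpha_1-\alpha_0$, so
\[
\textstyle\sum_p(\alpha_1-\alpha_0-1)\leq p_a(X'')\leq\deg X''-r .
\]
Hence $\sum_p(\alpha_1-1)\leq e-r$.

Let $z_p$ be a local parameter at $p$. Write $\delta_1=\delta_p+\xi\,d/dz_p$, where $\delta_p$ acts on the coefficients of Laurent series in $z_p$. For $f=\hat y_1/\hat y_0$, equation (\ref{eq_conn}) gives
\[
\delta_pf+\xi\,\frac{df}{dz_p}=\frac{\widehat{\delta y_1}-f\,\widehat{\delta y_0}}{\hat y_0}.
\]
The right side has order $\geq-\alpha_0$, the term $\delta_pf$ vanishes at $p$, and $df/dz_p$ has order $\alpha_1-\alpha_0-1$. So $\ord_p\xi\geq1-\alpha_1$. It follows that $\delta_1f_i$ has at most $2e'+e-r$ poles.

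If $p\in\Gamma'$ and $\alpha_1=1$, the right side vanishes at $p$, because $(\delta y_1)(p)=\delta(y_1(p))=0$. Then $\xi(p)=0$, and
\[
(\delta_1f_i)(p)=\delta\big(c_i(p)/c_1(p)\big)=0 .
\]
So $\delta_1f_i$ has at least $d-1-(e-r)$ zeros. Since $2e'+2(e-r)\leq2e'+e<d-1$, we conclude that $\delta_1f_i=0$. This proves the Claim.
\medskip

{\it Step 3. The space $S$ lifts to $L$.} Let $k_0\subset\Omega$ be the algebraic closure of $K_0(c)$. Let $G(f_2,f_3)=0$ be the irreducible equation of $C$, scaled so that one coefficient is $1$. By the Claim, each $\delta$ as in Step 2 kills the coefficients of $G$. These $\delta$ span all derivations of $K_1/K_0(c)$, so $G$ is defined over $k_0$. The values of $f_2$ and $f_3$ on $\Gamma'$ lie in $k_0$ too.

Thus $C$ and the points of $\Gamma'$ are defined over $k_0$, and $\delta_1$ is the extension of $\delta$ that kills $k_0(C)$. In particular, $\delta_1$ preserves every local ring of $C$, and commutes with evaluation on $\Gamma'$. By (\ref{eq_conn}), $\rho$ vanishes on $\Gamma'$.

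Let $x\in S\otimes K_1$ with $x\notin V'$. Choose $\delta$ with $\delta a=x$, and put $\hat x=\delta_1\hat a-\rho\hat a$. This is a lift of $x$. For every nonzero $y\in V''$,
\[
\frac{\hat x}{\hat a}=\frac{\delta_1(\hat a/\hat y)}{\hat a/\hat y}+\frac{\widehat{\delta y}}{\hat y}.
\]
The first term on the right has at most simple poles, and only at zeros and poles of $\hat a/\hat y$. At a given point of $C$, take $y$ of minimal order. This shows that $\hat x\in H^0(L(Z_x))$, where $Z_x$ is the base divisor of $V''$. It is disjoint from $\Gamma'$, and
\[
\deg Z_x\leq e-(v''-1)\leq g'+s\leq g .
\]
For $x\in V'$ we already have a lift, with $Z_x=0$.

Since $e+3g<d-1$, the map $x\mapsto\hat x$ is $K_1$-linear. So $S$ lifts to a base point free subspace of $H^0(L(Z))$, where $Z$ is the polar divisor of a general $\hat x$, and $\deg Z\leq g$.

We show that $Z=0$. For nonzero $x,x'\in S$ defined over $K_0$, the function $\hat x/\hat x'$ has degree at most $e+g$, and its values on $\Gamma'$ lie in $k_0$. Since $2(e+g)<d-1$, it is determined by these values, so it is defined over $k_0$. Thus the linear system $S$ on $C$ is defined over $k_0$.

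The divisor of its generic member $a$ is irreducible over $k_0(a)$. It remains so over $k_0K_1$, which is purely transcendental over $k_0(a)$. Now $Z$ is the base divisor of the subsystem $V'$. So it is defined over $k_0K_1$, and it is a proper part of the divisor of $a$. Hence $Z=0$.
\medskip

{\it Step 4. The space $T$ lifts to $L'$.} By Step 3, $C$ is the normalization of a curve $X\subset\PP S^*=\PP^{v-2}$ that contains $\Gamma'$ and has degree $e\leq2v-8$. Since $3e<d-1$, Lemma \ref{lemma_cubic} shows that $X$ is a component of the intersection of the cubics containing $\Gamma'$. Therefore $C$ and the points of $\Gamma'$ are defined over the algebraic closure of $K_0$.

Let $k_1$ be the algebraic closure of $K_0(c_1,c_2)$. Since $2e'<d-1$, the function $f_2$ is determined by its values on $\Gamma'$, so it is defined over $k_1$. So is its polar divisor $E$, which is the divisor of the section $\hat c_1$ of $L'$.

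Consider the elements $u\in T\otimes\Omega$ for which $u/c_1$ is the restriction to $\Gamma'$ of a function in $H^0(\mc O_C(E))$. They form a subspace defined over $k_1$. It contains $c_3$, which is generic over $k_1$. So it is all of $T\otimes\Omega$.
\medskip

{\it Step 5. Conclusion.} By (\ref{eq_tan}) and Lemma \ref{lemma_tan}, $ST$ has codimension at most one in $(VW)(-q)$. So the subspaces
\[
\{u\in T: x_0u\in ST\}\qquad\text{and}\qquad\{x\in S: xu_0\in ST\}
\]
have dimensions at least $w-2$ and $v-2$. Both are nonzero and defined over $K_0$, so they have no base points on $\Gamma'$. By Lemma \ref{lemma_lift}, (\ref{eq_e}) and (\ref{eq_room}), the elements $x_0$ and $u_0$ lift to $L(Z)$ and $L'(Z')$, with
\[
\deg Z\leq e'-w+3\leq g,\qquad\deg Z'\leq e-v+3\leq g .
\]
By (\ref{eq_room}), inequality (\ref{eq_goal}) holds. So $B$ contains a curve through $\Gamma'$, and by Lemma \ref{lemma_all} it contains one through $q$. This contradiction completes the proof of Theorem \ref{thm_pair}. \hfill$\Box$

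\subsection{Auxiliary results}\label{sec_aux}

\begin{lemma}\label{lemma_lift}
Let $\Gamma'$ be a finite subset of a smooth irreducible projective curve. Let $L_1,L_2$ be line bundles of degrees $e_1,e_2$, trivialized along $\Gamma'$, with $e_1+2e_2<|\Gamma'|$. Let $U_1,U_2$ be spaces of functions on $\Gamma'$ that lift to $H^0(L_1)$ and $H^0(L_2)$. Let $x$ be a function on $\Gamma'$. Suppose that $xU\subset U_1U_2$ for a subspace $U\subset U_2$ with no common zero on $\Gamma'$.

Then $x$ lifts to $H^0(L_1(Z))$, where $Z$ is an effective divisor disjoint from $\Gamma'$ and $\deg Z\leq e_2+1-\dim U$.
\end{lemma}

\begin{proof}
For $u\in U$, let $P_u\in H^0(L_1\otimes L_2)$ be a lift of $xu$. For $u,u'\in U$, the section $\hat u'P_u-\hat uP_{u'}$ vanishes on $\Gamma'$, so it is zero. Hence $P_u/\hat u$ does not depend on $u\neq0$. It lifts $x$, and its poles are bounded by the base divisor $Z$ of $U$.
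\end{proof}

\begin{lemma}\label{lemma_cubic}
Let $X\subset\PP^r$ be an integral nondegenerate curve of degree $e\leq2r-2$. At a general point of $X$, the intersection of the cubics containing $X$ has a one-dimensional Zariski tangent space.
\end{lemma}

\begin{proof}
Suppose not. Then, over a dense open subset of $X$, we can choose an algebraic family of planes $\Lambda_p$ that contain the tangent line to $X$ at $p$ and are tangent to all these cubics. Let $H$ be a general hyperplane. Let $Z\subset H$ be the scheme of length $2e$ formed by the points $p\in X\cap H$ together with the directions $\Lambda_p\cap H$. Every form of degree $\leq3$ that vanishes on $X$ vanishes on $Z$.

We claim that $Z$ is in linearly general position in $H$. Take a subscheme consisting of $i$ double and $k$ simple points, with $2i+k=r$. Its support consists of general points of $X$, and $H$ is a general hyperplane through them. Specialize $H$ to the span of the $i$ tangent lines and the $k$ points. In characteristic $0$, general points and tangent lines of a curve impose independent conditions on any linear system. So this span is a hyperplane, and it contains none of the $i$ planes $\Lambda_p$. For this special $H$ the lines $\Lambda_p\cap H$ are therefore the tangent lines, and the subscheme spans $H$. The claim follows by semicontinuity.

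Castelnuovo's inequality holds for finite schemes in linearly general position (\cite{EH2}), so $h_Z(t)\geq\min\{2e,\ t(r-1)+1\}$. Since $e\geq r$, we get
\[
3e+1\geq h_X(3)\geq\sum_{t=0}^3h_Z(t)\geq3r+\min\{2e,\ 3r-2\}.
\]
This forces $e\geq2r-1$, a contradiction.
\end{proof}

\end{document}
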